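\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Einstein deformations in rank two]{Einstein Deformations of Irreducible\\ Symmetric Spaces of Rank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct analogs of Poincar\'e--Einstein metrics modelled on irreducible symmetric spaces of higher rank. For such a space $X$ of non--compact type and rank two, the Furstenberg boundary carries two fibrations and a compatible filtration. We prove that every small deformation of this structure is the conformal infinity of a complete Einstein metric whose curvature is uniformly close to that of $X$. The metric determines the two fibrations up to isomorphism.

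In particular, every smooth projective plane close to the real, complex, quaternionic or octonionic one bounds a complete Einstein metric, from which it can be recovered. We obtain infinite dimensional families of pairwise non--isometric Einstein deformations of $SL(3,\R)/SO(3)$, $SL(3,\mathbb C)/SU(3)$, $SL(3,\mathbb H)/Sp(3)$, $E_{6(-26)}/F_4$, and $SO_0(2,n)/SO(2)\times SO(n)$ for $n\geq 3$. In the first case the metrics are asymptotically symmetric, and the structure at infinity is a curved parabolic geometry.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

A geometric structure on the boundary of a compactified symmetric space can sometimes be deformed, and one may then ask whether the Einstein metric in the interior follows the deformation. For real hyperbolic space this is the theorem of Graham and Lee \cite{GL}: each conformal structure near the round one is the conformal infinity of a Poincar\'e--Einstein metric on the ball. Biquard \cite{Biq} extended this to the other spaces of rank one, where the boundary carries a different parabolic geometry. Armstrong and Biquard \cite{AB} later allowed the model at infinity to vary from point to point.

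Much less is known in higher rank. \v Cap, Gover and Hammerl \cite{CGH} compactify many symmetric spaces inside generalized flag manifolds, and they propose to study curved analogs of these compactifications, with Poincar\'e--Einstein manifolds as the guiding example. From the analytic side, Biquard and Mazzeo \cite{BM1,BM2} set up the program of describing the Einstein deformations of a symmetric space by structures on its Furstenberg boundary. They carried it out for products of two spaces of rank one. To our knowledge, no irreducible space of higher rank has been treated so far.

Two rigidity results show that the irreducible case needs a different approach. The curved analogs of \cite{CGH} are holonomy reductions of Cartan geometries. If such a reduction is torsion free in the interior, then in irreducible higher rank it is locally symmetric there, by Simons' theorem \cite{Simons}. If one only keeps the Einstein equation, there is still Bamler's theorem \cite{Bam} that an Einstein metric which is uniformly close to the symmetric one is isometric to it.

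The aim of this article is to show that Einstein deformations nevertheless exist in abundance. Let $X$ be irreducible of rank two. Its Furstenberg boundary $F$ fibers over two smaller flag manifolds, and $TF$ is filtered by the positive roots. We call a deformation of these data a flag structure. Our main results, Theorems \ref{thm-ex} and \ref{thm-rec}, say that \emph{every flag structure close to the standard one is the conformal infinity of a complete Einstein metric with curvature uniformly close to that of $X$, and isometric metrics have isomorphic boundaries}. For the root system $A_2$, flag structures are smooth projective planes, of which there are many non--classical ones. For $SO(2,n)$, they arise from families of Legendrian spheres in the space of light rays. In all these cases we get infinite dimensional families of Einstein metrics. The restriction to rank two is natural, since by Tits' theorem \cite{Tits} thick irreducible spherical buildings of rank at least three are all of Moufang type.

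As in \cite{GL,Biq,BM2}, we build an approximate solution and correct it in Bianchi gauge. The difference is that we do not ask the error to decay. We write down a metric whose curvature is \emph{uniformly} close to that of $X$, and we use the $L^\infty$ estimate behind Bamler's rigidity theorem to invert the linearized operator on this new background. This avoids the auxiliary equations on the boundary faces and the parametrix construction that are needed in \cite{BM2}. The price is that the boundary structure cannot be read off from an asymptotic expansion. We recover it instead from the large scale geometry, in the spirit of Mostow \cite{Mostow}.

The article is organized as follows. Section \ref{2} introduces flag structures and constructs the approximate solutions, see Proposition \ref{prop-fill}. Section \ref{3} contains the two main theorems. In Section \ref{4} we apply them to the two families of examples. Theorem \ref{thm-planes} deals with projective planes, and Theorem \ref{thm-moduli} produces families of pairwise non--isometric metrics with any number of parameters. Finally, Theorem \ref{thm-asy} shows that for $SL(3,\R)/SO(3)$ the curvature of our metrics converges to the symmetric one at infinity.

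\section{Deformed compactifications}\label{2}

In this section we describe the structure at infinity of a symmetric space of rank two and its deformations. We then attach a complete metric to each small deformation.

\subsection{Polar coordinates}\label{2.1}
We refer to \cite{Helgason} for the facts collected here. Throughout, $X=G/K$ is an irreducible symmetric space of non--compact type and rank two, with base point $o$, and $G$ is the identity component of its isometry group. The metric $g_X$ is given by the Killing form, so $\Ric=-\frac12g_X$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, choose a maximal abelian subspace $\mathfrak a\subset\mathfrak p$ and a closed Weyl chamber $\cC\subset\mathfrak a$, and let $\al_1,\al_2$ be the simple restricted roots. The letter $\be$ always denotes a positive restricted root. If $i\in\{1,2\}$, then $j$ is the other index.

Each $x\in X$ lies in $K\exp(H)o$ for a unique $H=H(x)\in\cC$. We put $t_i=\al_i(H)$ and call $x$ \emph{regular} if $t_1,t_2>0$. Define $H_i\in\cC$ by $\al_i(H_i)=0$ and $\al_j(H_i)=1$. Thus $\be(H_i)$ is the coefficient of $\al_j$ in $\be$. Let $M$ and $K_i$ be the centralizers in $K$ of $\mathfrak a$ and of $H_i$. The Furstenberg boundary $F=K/M$ has two fibrations $\pi_i:F\to F_i=K/K_i$, whose fibers are spheres of positive dimension.

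The root decomposition $\mathfrak k=\mathfrak m\oplus\bigoplus\mathfrak k_\be$ induces a splitting $TF=\bigoplus E_\be$, and the negative of the Killing form gives metrics $\gamma_\be$ on the summands. The vertical bundle of $\pi_i$ is $V_i=E_{\al_i}\oplus E_{2\al_i}$, where the second summand may be zero. For the map $\Phi(kM,H)=k\exp(H)o$ we have
\begin{equation}\label{polar}
\Phi^*g_X=|dH|^2+\sum_\be\sinh^2\be(H)\,\gamma_\be .
\end{equation}
Letting $t_1$ and $t_2$ run through $[0,\infty]$ yields the Satake--Furstenberg compactification of $X$. Its boundary consists of two faces, which fiber over $F_1$ and $F_2$, and the corner $F$.

We also need coordinates that are smooth across the wall $t_i=0$. Let $\mathfrak q_i$ be the orthocomplement of $H_i$ in its centralizer in $\mathfrak p$. The map $([k,Y],s)\mapsto k\exp(Y+sH_i)o$ identifies an open subset of $(K\times_{K_i}\mathfrak q_i)\times\R$ with $\{t_j>0\}\subset X$. Here $H$ is a function of $|Y|$ and $s$, we have $s\geq t_j$, and $t_i$ is a constant multiple of $|Y|$. So $\{t_j>0\}$ fibers over $F_i$, and the invariant connection on $K\to F_i$ defines a horizontal distribution. It is orthogonal to the fibers, and at regular points it corresponds to $V_i^\perp\subset TF$.

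We have $TF_i=\bigoplus_{l\geq1}W_l$, where $W_l$ is induced by the sum of the $\mathfrak k_\be$ with $\be(H_i)=l$. The horizontal lifts of the $W_l$ are mutually orthogonal, and an element $\eta$ of this sum gives a horizontal vector of length
\begin{equation}\label{wall}
|\sinh(\ad(Y+sH_i))\eta| .
\end{equation}
After multiplication by $e^{-2ls}$, the square of \eqref{wall} is a polynomial in $e^{-s}$ with coefficients smooth in $Y$. For bounded $Y$ and $t_j\geq1$, it is uniformly positive definite in $\eta$.

\subsection{Flag structures}\label{2.2}
For $\la$ in the monoid generated by $\al_1$ and $\al_2$, write $\be\leq\la$ if $\la-\be$ lies in this monoid, and put $T^\la=\bigoplus_{\be\leq\la}E_\be$. The bracket relations of the root spaces give $[T^\la,T^\mu]\subset T^{\la+\mu}$. This is the property we keep when deforming.

\begin{definition}\label{def-flag}
A \emph{flag structure} $\cF=(\pi_1',\pi_2',\Theta)$ consists of submersions $\pi_i':F\to F_i$ and an automorphism $\Theta$ of the vector bundle $TF$ such that
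\begin{itemize}
\item[(a)] $V_i':=\ker d\pi_i'$ equals $\Theta V_i$ for $i=1,2$,
\item[(b)] $[\Theta T^\la,\Theta T^\mu]\subset\Theta T^{\la+\mu}$ for all $\la$ and $\mu$.
\end{itemize}
We write $\|\cF\|$ for the $C^{10}$--distance from $\cF$ to the standard structure $(\pi_1,\pi_2,\id)$. An \emph{isomorphism} between two flag structures is a homeomorphism of $F$ that maps the fibers of each of the two fibrations of the first structure onto those of the second. For the root system $A_2$, we allow it to interchange the two fibrations.
\end{definition}

The map $\Theta$ only serves to split the filtration and to supply metrics $\gamma'_\be=\Theta_*\gamma_\be$ on the bundles $\Theta E_\be$. With these we form the model metric
\begin{equation}\label{model}
g_0=|dH|^2+\sum_\be\sinh^2\be(H)\,\gamma'_\be .
\end{equation}

\begin{definition}\label{def-inf}
A complete metric $g$ on $X$ has \emph{conformal infinity} $\cF$ if for some $R$ there is a continuous map $\Psi$ from $F\times\{H\in\cC:|H|>R\}$ onto the complement of a compact set with the following properties. It is a quotient map which identifies precisely the points of each fiber of $\pi_i'$ over each point of the wall $\al_i=0$. Over the open chamber it is a diffeomorphism onto its image, and $\Psi^*g$ is uniformly equivalent to $g_0$.
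\end{definition}

Thus $(X,g)$ is compactified just like the symmetric space, with the fibrations $\pi'_i$ in place of the $\pi_i$.

\begin{example}\label{ex}
(1) The restricted root system is $A_2$ for the four spaces
\[
SL(3,\R)/SO(3),\quad SL(3,\mathbb C)/SU(3),\quad SL(3,\mathbb H)/Sp(3),\quad E_{6(-26)}/F_4 .
\]
Here $F_1$ and $F_2$ are the spaces of lines and of points of the projective plane over $\R$, $\mathbb C$, $\mathbb H$ or $\mathbb O$, and $F\subset F_1\times F_2$ is the incidence relation. Any submanifold of $F_1\times F_2$ that is $C^2$--close to $F$ is the incidence relation of a smooth projective plane. This follows from \cite{BI}, see Section 3 of \cite{McKay}.

Parametrize such a submanifold by $F$ and let $\pi_i'$ be the two projections. Let $\Theta$ be the orthogonal projection to $V_i'$ on $V_i$, and the identity on $E_{\al_1+\al_2}$. The only non--zero bundles $\Theta T^\la$ are $V_1'$, $V_2'$ and $TF$, and (b) just says that each $V_i'$ is involutive. So we have a flag structure. In the real case, the line fields $V_1'$ and $V_2'$ form a path geometry, that is, a parabolic geometry associated to the Borel subgroup of $SL(3,\R)$, see \cite{CS}.

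\smallskip

(2) Let $X=SO_0(2,n)/SO(2)\times SO(n)$ with $n\geq3$. This is the rank two member of the family studied in Section 3 of \cite{CGH}. The positive roots are $\al_1,\al_2,\al_1+\al_2,\al_1+2\al_2$. The space $F_2$ is the conformal compactification of $n$--dimensional Minkowski space, and $F_1$ is the $(2n-3)$--dimensional manifold of its light rays. The bundle $W_1\subset TF_1$ is a contact structure, and $\pi_1$ embeds each fiber of $\pi_2$ as a Legendrian sphere.

Put $\pi_2'=\pi_2$, and let $\pi_1'$ be any map close to $\pi_1$ whose restriction to each fiber of $\pi_2$ is still Legendrian. Then $\mathcal D=(d\pi_1')^{-1}W_1$ contains $V_1'$ and $V_2$. Let $\Theta$ be the orthogonal projection to $V_1'$ on $V_1$, the orthogonal projection to $\mathcal D$ on $E_{\al_1+\al_2}$, and the identity on the other two summands. The non--zero bundles $\Theta T^\la$ are $V_1'$, $V_2$, $\mathcal D$ and $TF$. Condition (b) reduces to involutivity of $V_1'$ and $V_2$ together with $[V_1',\mathcal D]\subset\mathcal D$, and all of this holds by construction.
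\end{example}

\subsection{Almost symmetric metrics}\label{2.3}
We say that the curvature of a Riemannian manifold is \emph{$\delta$--close to that of $X$} at a point if some linear isometry from the tangent space to $\mathfrak p$ carries the curvature tensor to within $\delta$ of the curvature tensor of $g_X$. A complete manifold is \emph{$\delta$--almost symmetric} if this holds at every point and the first four covariant derivatives of the curvature are bounded by $\delta$.

We will check this in frames. By the \emph{data} of a local frame for a metric we mean its Gram matrix, the inverse of that matrix, its structure functions, and the iterated derivatives of all these along the frame up to order six. By the Koszul formula, the components of the curvature and of its first four derivatives are universal polynomials in the data. So it suffices to find frames whose data are uniformly bounded and close to the data of frames for $g_X$.

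From now on $\delta=\|\cF\|$ is small. The letter $C$ and the symbol $O(\delta)$ refer to constants depending only on $X$. For smooth objects on a compact manifold, $O(\delta)$ includes as many derivatives as enter into the frame data.

\subsection{Filling in a flag structure}\label{2.4}
The metric \eqref{model} is in general singular along the walls. The next result repairs this. Its last part will only be used in Section \ref{3.3}.

\begin{prop}\label{prop-fill}
There is $R>0$ such that each flag structure $\cF$ with sufficiently small $\delta=\|\cF\|$ determines a metric $g$ on $X$ and a map $\Psi:F\times\cC\to X$, with $H(\Psi(f,H))=H$, that have the following properties.

(1) The metric $g$ is complete and $C\delta$--almost symmetric.

(2) It has conformal infinity $\cF$ with respect to $\Psi$. For $|H|>R$, the metrics $\Psi^*g$ and $g_0$ agree up to a factor $1+O(\delta)$, and the map $p_i:\Psi(f,H)\mapsto\pi_i'(f)$ is smooth across the wall $t_i=0$.

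(3) For each $x$ there are a point $x_0$ with $H(x_0)=H(x)$ and a linear isomorphism $I:T_xX\to T_{x_0}X$ which carries $g$ and its curvature to $g_X$ and its curvature up to $O(\delta)$. If $x$ is regular, then $dH\circ I=dH$. If $x=\Psi(f,H)$ with $|H|>R$, then $I$ maps the velocity of $\sigma\mapsto\Psi(f,\sigma H)$ at $\sigma=1$ to the velocity of the geodesic from $o$ that reaches $x_0$ at time $1$.
\end{prop}

\begin{proof}
Choose $R$ such that $|H|\geq R-1$ implies $\max(t_1,t_2)\geq10$. Until the last step we work in the region $|H|\geq R-1$.

\smallskip\emph{The map $\Psi$.} There are diffeomorphisms $\ph_i=\id+O(\delta)$ of $F$ with $\pi_i'=\pi_i\circ\ph_i$. For example, let $\ph_i(f)$ be the end point of the horizontal lift at $f$ of the short geodesic from $\pi_i(f)$ to $\pi_i'(f)$. Any such choice will do, and for $SL(3,\R)$ we make a different one in Section \ref{4.3}. Write $\ph_i=\exp(v_i)$ for small vector fields $v_i$. Take a cutoff function $\tilde\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and put
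\[
\Psi(f,H)=\Phi\bigl(\exp_f(\tilde\chi(t_1)v_1+\tilde\chi(t_2)v_2),H\bigr).
\]
For $t_i\leq2$ we have $\Psi(f,H)=\Phi(\ph_i(f),H)$. So $\Psi$ makes the identifications required in Definition \ref{def-inf}, and near the wall $p_i$ is the bundle projection from Section \ref{2.1}.

\smallskip\emph{Away from the walls.} Cover $F$ by finitely many local orthonormal frames $\xi_a$ with $\xi_a\in E_{\be_a}$. On the region $t_1,t_2\geq1$ of $F\times\cC$, consider the frame consisting of an orthonormal basis of $\mathfrak a$ and the fields $e_a=e^{-\be_a(H)}\Theta\xi_a$. Its Gram matrix for $g_0$ is diagonal, with entries $1$ and $\frac14(1-e^{-2\be_a(H)})^2$, and is independent of $\cF$. If $c_{ab}^c$ are the structure functions of the frame $\Theta\xi_a$, then for $Z\in\mathfrak a$ we get
\begin{equation}\label{brackets}
[Z,e_a]=-\be_a(Z)e_a,\qquad [e_a,e_b]=\sum_c e^{(\be_c-\be_a-\be_b)(H)}c_{ab}^c\,e_c .
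\end{equation}
By condition (b), $c_{ab}^c$ vanishes unless $\be_c\leq\be_a+\be_b$, so no growing exponential occurs. Differentiation along the frame only multiplies by constants or by further decaying exponentials, and differentiates the $c_{ab}^c$ along the $\Theta\xi_a$. Hence the data are uniformly bounded. They differ by $O(\delta)$ from the data obtained for $\Theta=\id$, which by \eqref{polar} belong to $g_X$.

\smallskip\emph{Near a wall.} Put $T_l=\bigoplus_{\be(H_i)\leq l}E_\be$, so $T_0=V_i$. Each $T_l$ is one of the bundles $T^\la$, and (b) gives $[\Theta T_l,\Theta T_m]\subset\Theta T_{l+m}$. In particular, $\Theta T_l$ contains $V_i'$ and is stable under brackets with $V_i'$. As the fibers of $\pi_i'$ are connected, $\Theta T_l$ is the preimage under $d\pi_i'$ of a subbundle $W'_{\leq l}\subset TF_i$. These subbundles satisfy $[W'_{\leq l},W'_{\leq m}]\subset W'_{\leq l+m}$, and they are $O(\delta)$--close to $W_{\leq l}=W_1\oplus\dots\oplus W_l$. Define $\Theta_i$ on $W_l$ to be the orthogonal projection to $W'_{\leq l}$. This is an automorphism $\Theta_i=\id+O(\delta)$ of $TF_i$ with $\Theta_iW_{\leq l}=W'_{\leq l}$.

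On $\{t_i<3\}\subset X$, let $\hat\Theta_i$ act as the identity on vertical vectors and as $\Theta_i$ on horizontal ones. Define $g_i=(\hat\Theta_i)_*g_X$. This is a smooth metric, also along the wall.

A local section of $K\to F_i$ gives fiber coordinates $(Y,s)$ and a frame $\zeta_a\in W_{l_a}$ of $TF_i$. Finitely many such sections suffice. We use the frame made of the coordinate fields of $(Y,s)$ and the horizontal lifts of $e^{-l_as}\Theta_i\zeta_a$. Its Gram matrix for $g_i$ is a function of $(Y,s)$ that is independent of $\cF$. By \eqref{wall}, this matrix, its inverse and all their derivatives are bounded. The bracket of two of the horizontal fields has horizontal components with factors $e^{(l_c-l_a-l_b)s}$, and these only occur for $l_c\leq l_a+l_b$. All other structure functions are constants or come from the connection and its curvature, multiplied by decaying exponentials. Since $Y$ is bounded, the data are again bounded and $O(\delta)$--close to those for $\Theta_i=\id$, which belong to $g_X$.

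\smallskip\emph{The overlap.} Let $0<t_i\leq2$. In polar coordinates, $\hat\Theta_i$ is an automorphism of $TF$ independent of $H$. Consider
\[
A=\hat\Theta_i^{-1}\circ d\ph_i\circ\Theta=\id+O(\delta).
\]
The bundle $\Theta T_l$ is the preimage of $W'_{\leq l}$ under $d\pi_i'$. So $d\ph_i$ maps it to the preimage of $W'_{\leq l}$ under $d\pi_i$, which $\hat\Theta_i^{-1}$ maps to $T_l$. Thus $A$ preserves each $T_l$. In other words, its matrix with respect to the $\xi_a$ satisfies
\begin{equation}\label{triang}
A_a^b=0\quad\text{unless}\quad\be_b(H_i)\leq\be_a(H_i).
\end{equation}
The metric $\Psi^*g_i$ is the pullback of \eqref{polar} under $A$. In orthonormal frames for $g_0$ and \eqref{polar}, the matrix of $A$ has the entries $A_a^b\sinh\be_b(H)/\sinh\be_a(H)$. By \eqref{triang} and since $t_i\leq2$, the quotients that occur here are bounded. For $\be_a(H_i)=0$ this uses that $\be_a$ and $\be_b$ are then both multiples of $\al_i$. Hence $\Psi^*g_i$ and $g_0$ agree up to a factor $1+O(\delta)$.

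For $1\leq t_i\leq2$, the matrix of $A$ in the rescaled frames has the entries $A_a^be^{(\be_b-\be_a)(H)}$, and by \eqref{triang} the exponents are bounded above. So the components of $\Psi^*g_i-g_0$ in the frame $e_a$ are $O(\delta)$, together with their derivatives along the frame.

\smallskip\emph{Gluing.} Take a cutoff function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
\hat g=\chi(t_1)g_1+\chi(t_2)g_2+(1-\chi(t_1)-\chi(t_2))\Psi_*g_0 .
\]
This is a smooth metric on $\{|H|\geq R-1\}$. By the last three steps, every point has a frame whose data for $\hat g$ are bounded and $O(\delta)$--close to data of $g_X$. On the compact shell $R-1\leq|H|\leq R$ we have $\hat g=g_X+O(\delta)$. Using a cutoff in $|H|$ on this shell, we get a metric $g$ equal to $g_X$ inside and to $\hat g$ outside.

The proper function $|H|$ is $1$--Lipschitz for each of the metrics used, so $g$ is complete. This proves (1) and (2). For (3), let $I$ be the identity if $|H|\leq R$. Otherwise let $I$ map the frame used above to the corresponding frame for $g_X$. In the first kind of frame this map is the identity on $\mathfrak a$ and preserves $TF$. In the second kind it is the identity on vertical vectors and preserves the horizontal distribution. Both claims about $I$ follow.
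\end{proof}

\section{Einstein metrics with prescribed conformal infinity}\label{3}

We now correct the metrics of Proposition \ref{prop-fill} to Einstein metrics, and show that the result remembers the flag structure.

\subsection{The linearized operator}\label{3.1}
On symmetric two--tensors we consider $L=\Delta_L+1$, where $\Delta_L$ is the Lichnerowicz Laplacian. If $\Ric=-\frac12g$, this is the Einstein operator $\nabla^*\nabla-2\mathring R$, see \cite{Besse}. We use two results of Bamler \cite{Bam}. They hold for all Einstein symmetric spaces of non--compact type without real or complex hyperbolic factors, and hence for $X$.

\begin{thm}[Bamler]\label{thm-bam}
(1) There are $c,C>0$ such that the heat kernel $k_t$ of $L$ on $(X,g_X)$ satisfies $\|k_t\|_{L^1}\leq Ce^{-ct}$ for all $t>0$.

(2) There is $\epsilon>0$ such that every metric $g$ on $X$ with $\Ric(g)=-\frac12g$ and $(1-\epsilon)g_X<g<(1+\epsilon)g_X$ is isometric to $g_X$.
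\end{thm}

Part (1) is the estimate on which Theorem 1.1 of \cite{Bam} rests. It is obtained there from Theorem 1.8 and the computations in Section 5. Part (2) is Corollary 1.3 of that article.

On a $\delta$--almost symmetric manifold with $\delta\leq1$, the exponential map is a local diffeomorphism on balls of a fixed radius. The pulled back metrics are bounded there in $C^4$. We define the H\"older norms $\|h\|_{0,1/2}$ and $\|h\|_{2,1/2}$ as the suprema of the usual norms of the pullbacks of $h$ to these balls. Schauder estimates then hold with uniform constants.

\begin{prop}\label{prop-inv}
There are $\delta_0,C>0$ such that on each $\delta_0$--almost symmetric manifold the operator $L:C^{2,1/2}\to C^{0,1/2}$ is invertible, with $\|L^{-1}\|\leq C$.
\end{prop}

\begin{proof}
The operator $L$ differs from $\nabla^*\nabla$ by a bounded term of order zero. So for a fixed large $\sigma_0$, the maximum principle and an exhaustion by Dirichlet problems show that $L+\sigma_0$ is invertible. By the continuity method and the Schauder estimates, it suffices to prove a uniform bound
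\[
\sup|h|\leq C\|(L+\sigma)h\|_{0,1/2}\qquad\text{for }h\in C^{2,1/2},\ \sigma\in[0,\sigma_0].
\]
Suppose that this fails on a sequence of $\delta_n$--almost symmetric manifolds with $\delta_n\to0$. Then there are $\sigma_n\to\sigma$, tensors $h_n$ with $\sup|h_n|=1$ and $(L+\sigma_n)h_n\to0$, and points $x_n$ with $|h_n(x_n)|\geq\frac12$.

Identify the tangent space at $x_n$ with $\mathfrak p$ as in Section \ref{2.3}. In parallel frames along geodesics from $x_n$, the curvature converges to that of $X$, uniformly up to any fixed length. By the Jacobi equation, the pullbacks of the metrics under $\exp_{x_n}$ converge to $\exp_o^*g_X$ on compact subsets of $\mathfrak p$. They are locally bounded in $C^4$, so the convergence is in $C^3$. A subsequence of the $h_n$ therefore converges to a bounded solution $h\neq0$ of $(L+\sigma)h=0$ on $X$.

Now $e^{\sigma t}h$ solves the heat equation for $L$ and is bounded on finite time intervals. So it is the convolution of $h$ with $k_t$, and part (1) of Theorem \ref{thm-bam} gives $e^{\sigma t}\leq Ce^{-ct}$ for all $t$. This is a contradiction.
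\end{proof}

\subsection{The existence theorem}\label{3.2}
We can now solve the Einstein equation.

\begin{thm}\label{thm-ex}
Let $X$ be an irreducible symmetric space of non--compact type and rank two. There are $\delta_0,C>0$ such that every flag structure $\cF$ with $\|\cF\|\leq\delta_0$ is the conformal infinity of a complete smooth metric $g_\cF$ on $X$ with
\[
\Ric(g_\cF)=-\tfrac12g_\cF ,
\]
whose curvature is $C\|\cF\|$--close to that of $X$ at every point. This metric has properties (2) and (3) of Proposition \ref{prop-fill}. It equals $g_X$ for the standard structure, and it depends continuously on $\cF$, from the $C^\infty$ topology to the local $C^2$ topology.
\end{thm}

\begin{proof}
Let $g$ be the metric from Proposition \ref{prop-fill}. Following \cite{Biq}, consider the Bianchi operator $B_gh=-\operatorname{div}_gh+\frac12d\tr_gh$ and the equation
\[
N(h):=\Ric(g+h)+\tfrac12(g+h)+\operatorname{Sym}\nabla^{g+h}(B_gh)=0 .
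\]
We have $N(h)=N(0)+\frac12Lh+Q(h)$. Here $\|N(0)\|_{0,1/2}\leq C\delta$, $Q(0)=0$, and for small $h$ and $h'$
\[
\|Q(h)-Q(h')\|_{0,1/2}\leq C(\|h\|_{2,1/2}+\|h'\|_{2,1/2})\|h-h'\|_{2,1/2}.
\]
By Proposition \ref{prop-inv} and the contraction principle, $N$ has exactly one zero $h$ in a ball of fixed radius in $C^{2,1/2}$, and $\|h\|_{2,1/2}\leq C\delta$. The equation is elliptic, so $h$ is smooth.

Put $g_\cF=g+h$ and $v=B_gh$. Applying the Bianchi operator of $g_\cF$ to $N(h)=0$ gives $\nabla^*\nabla v-\Ric(v)=0$ with respect to $g_\cF$. Since $h$ is small in $C^2$, we have $\Ric(g_\cF)\leq-\frac14g_\cF$, and hence $-\nabla^*\nabla|v|^2\geq\frac12|v|^2$. As $v$ is bounded and $g_\cF$ is complete with bounded curvature, the Omori--Yau maximum principle implies $v=0$. Thus $g_\cF$ is Einstein.

The bound on $h$ transfers the curvature estimate and properties (2) and (3) from $g$ to $g_\cF$. For the standard structure, $g=g_X$ and $h=0$. Finally, if $\cF_n\to\cF$, then the metrics from Proposition \ref{prop-fill} converge locally smoothly. Every subsequence of the corrections $h_n$ has a further subsequence converging locally in $C^2$ to a zero of $N$ of norm at most $C\delta_0$. By uniqueness this limit is $h$.
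\end{proof}

The proof also shows that $g_\cF$ is the only Einstein metric with constant $-\frac12$ that is in Bianchi gauge with respect to $g$ and close to $g$ in $C^{2,1/2}$.

\subsection{Recovering the boundary}\label{3.3}
An isometry between two of our metrics need not respect the base points or the maps $\Psi$. Nevertheless it acts on the boundaries.

\begin{thm}\label{thm-rec}
If $\delta_0$ is small enough, then every isometry $\psi:(X,g_\cF)\to(X,g_{\tilde\cF})$ between two of the metrics of Theorem \ref{thm-ex} induces an isomorphism from $\cF$ to $\tilde\cF$. In particular, $g_\cF$ is not locally symmetric unless $\cF$ is isomorphic to the standard structure.
\end{thm}

\begin{proof}
We mark the objects belonging to $\tilde\cF$ by a tilde. Terms written as $O(1)$, and the meaning of ``far out'', may depend on $\psi$.

\smallskip\emph{Two distance functions.} For a tangent vector $v$, let $|v|_\infty$ be the square root of the largest eigenvalue of the Jacobi operator $w\mapsto-R(w,v)v$. Let $d_\infty$ be the associated length distance. Both $d_\infty$ and the Riemannian distance $d$ are preserved by $\psi$.

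Let $\be_0$ be the highest root. For $g_X$ and $v\in\mathfrak p$, the number $|v|_\infty$ is the operator norm of $\ad(v)$ on $\mathfrak g$. It is comparable to $|v|$ and equals $\be_0(v)$ for $v\in\cC$. If $\xi$ is a unit vector in the root space of $\be_0$, then $\langle\ad(v)\xi,\xi\rangle$ is the value of $\be_0$ on the $\mathfrak a$--component of $v$. So at regular points of $(X,g_X)$ we have $|\be_0(dH(v))|\leq|v|_\infty$, and of course $|dH(v)|\leq|v|$. Along geodesics from $o$, the speeds for the two norms are the rates of growth of $\be_0(H)$ and $|H|$.

By part (3) of Proposition \ref{prop-fill}, these statements hold for $g_\cF$ up to factors $1+O(\delta_0)$. Here the geodesics are replaced by the rays $\sigma\mapsto\Psi(f,\sigma H)$ outside a compact set. The non--regular points form a set of codimension at least two, which can be avoided when estimating lengths. We conclude that
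\begin{align*}
d(o,x)&=(1+O(\delta_0))|H(x)|+O(1),\\
d_\infty(o,x)&=(1+O(\delta_0))\be_0(H(x))+O(1).
\end{align*}
Put $u=H/|H|$. Comparing with the same formulas for $\tilde\cF$, we obtain for $x$ far out
\begin{equation}\label{dir}
|H(\psi x)|\geq\tfrac12|H(x)|,\qquad \be_0(u(\psi x))=\be_0(u(x))+O(\delta_0).
\end{equation}

\smallskip\emph{Directions.} Let $J$ be the arc of unit vectors in $\cC$, which has length at least $\pi/6$. Let $u_0$ be its midpoint, $u_i$ its end point on the wall $\al_i=0$, and $J_i$ the arc from $u_0$ to $u_i$. For the root systems $B_2$, $BC_2$ and $G_2$, the highest root lies on a wall, so $\be_0$ is strictly monotone on $J$. For $A_2$ it is strictly monotone on each $J_i$ and symmetric about $u_0$.

Put $\eta=\pi/100$. If $\delta_0$ is small, then \eqref{dir} shows that far out $u(\psi x)$ is within $\eta$ of $u(x)$ or, for $A_2$, of its mirror image. The set of points far out for which $u(x)\in J_i$ has distance at least $2\eta$ from $u_0$ is connected, and on it $u(\psi x)\neq u_0$. Hence there is an index $\tau(i)$ such that far out, $u(x)\in J_i$ implies that $u(\psi x)$ is within $3\eta$ of $J_{\tau(i)}$. Since $\psi$ is proper and onto, $\tau$ is a permutation. It is trivial unless the root system is $A_2$.

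\smallskip\emph{The boundary map.} Write regular points as $x=\Psi(f(x),H(x))$. If $\Theta E_\be$ is not contained in $V_i'$, then $\be(H)\geq t_j$. So part (2) of Proposition \ref{prop-fill} gives, for $|H|>R$,
\begin{equation}\label{decay}
|df(v)|\leq\frac{C|v|}{\sinh\min(t_1,t_2)},\qquad |dp_i(v)|\leq\frac{C|v|}{\sinh t_j}.
\end{equation}
The second estimate extends to the wall $t_i=0$ by continuity.

The curve $\rho\mapsto\psi\Psi(f,\rho u_0)$ has bounded speed. For large $\rho$, both $t_1$ and $t_2$ are at least $c\rho$ on it, for some $c>0$. By \eqref{decay}, the limit
\[
a(f)=\lim_{\rho\to\infty}\tilde f(\psi\Psi(f,\rho u_0))
\]
exists uniformly in $f$, so $a:F\to F$ is continuous. The arcs $u\mapsto\Psi(f,\rho u)$ have length $O(\rho)$. Hence $u_0$ can be replaced by any $u$ within $\eta$ of it, at the cost of an error $O(\rho e^{-c\rho})$, and the convergence remains uniform.

Let $b$ be the map obtained in the same way from $\psi^{-1}$. Write $\psi\Psi(f,\rho u_0)=\tilde\Psi(f_\rho,\rho'u_\rho)$. Then $f_\rho\to a(f)$, $\rho'\to\infty$, and $u_\rho$ is within $\eta$ of $u_0$. Applying $\psi^{-1}$ and using uniformity, we get $f=\lim b(f_\rho)=b(a(f))$. By symmetry, $a$ is a homeomorphism with inverse $b$.

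Finally, move $u$ along $J_i$ from $u_0$ to $u_i$. The image of $\Psi(f,\rho u)$ under $\psi$ stays at a definite angle from the wall whose index is not $\tau(i)$. By \eqref{decay}, $\tilde p_{\tau(i)}$ changes by $O(\rho e^{-c\rho})$ along this image. Therefore
\[
\tilde\pi'_{\tau(i)}(a(f))=\lim_{\rho\to\infty}\tilde p_{\tau(i)}\bigl(\psi\Psi(f,\rho u_i)\bigr).
\]
The point $\Psi(f,\rho u_i)$ depends only on $\pi_i'(f)$. So $a$ maps fibers of $\pi'_i$ into fibers of $\tilde\pi'_{\tau(i)}$. The analogous statement holds for $b$, and hence $a$ is an isomorphism.

For the last claim, note that there are only finitely many simply connected symmetric spaces of a given dimension with Einstein constant $-\frac12$. If $\delta_0$ is small and $g_\cF$ is locally symmetric, it is thus isometric to $g_X$.
\end{proof}

\section{Einstein metrics related to projective planes\\ and to $SO(2,n)$}\label{4}

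In this section we apply the general results to the two families in Example \ref{ex}. The main task is to show that they contain many isomorphism classes.

\subsection{Smoothness of isomorphisms}\label{4.1}
An isomorphism $a$ of flag structures induces homeomorphisms $a_1$ and $a_2$ between the bases of the fibrations. For projective planes, this is a continuous collineation or duality. B\"odi and Kramer \cite{BK} proved that every continuous isomorphism between smooth projective planes is smooth. Together with Theorems \ref{thm-ex} and \ref{thm-rec}, this gives the following.

\begin{thm}\label{thm-planes}
Let $X$ be one of the four spaces in part (1) of Example \ref{ex}. Every smooth projective plane that is sufficiently $C^\infty$--close to the corresponding classical plane is the conformal infinity of a complete Einstein metric on $X$, with curvature uniformly close to the symmetric one. If two of these metrics are isometric, then the planes are smoothly isomorphic or smoothly dual to each other.
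\end{thm}

For $SO(2,n)$ we need a substitute for \cite{BK}. The following lemma and its proof are due to Hawking, see \cite{HKM}. We include the argument to cover all dimensions.

\begin{lemma}\label{lem-haw}
Let $a$ be a homeomorphism between open subsets of Minkowski space of dimension $n\geq3$. If $a$ and $a^{-1}$ map segments of light rays to segments of light rays, then $a$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Fix a point $p$. Choose light rays $\ell_0,\dots,\ell_n$ through $p$ such that any $n$ of their directions are linearly independent, and the same holds for their images. Since $n\geq3$, both conditions are open and dense. Take $q_k\in\ell_k\setminus\{p\}$ close to $p$ and a second light ray $c_k$ through $q_k$.

For $p'$ near $p$, let $y_k(p')$ be the affine parameter of the point of $c_k$ that is null separated from $p'$. This is a smooth function, and $dy_k(p)$ is a non--zero covector dual to $\ell_k$. So $y=(y_1,\dots,y_n)$ is a chart, and $y_0=w(y)$ for a smooth function $w$ with non--zero partial derivatives. The same construction near $a(p)$ gives $\tilde y_k\circ a=b_k\circ y_k$ for continuous monotone functions $b_k$ of one variable, and
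\[
b_0(w(y))=\tilde w(b_1(y_1),\dots,b_n(y_n)).
\]
By Lebesgue's theorem, $b_2$ is differentiable at some point close to $y_2(p)$. Fixing $y_2$ there and varying $y_1$, we see that $b_0$ is differentiable near $y_0(p)$. Solving the identity for $b_k$ shows that each $b_k$ is as regular as $b_0$. Now differentiate with respect to $y_2$:
\[
b_0'(w(y))\,\partial_2w(y)=\partial_2\tilde w(b_1(y_1),\dots,b_n(y_n))\,b_2'(y_2).
\]
Varying only $y_1$, we see that $b_0'$ is as regular as $b_1$. By induction all $b_k$ are smooth. So $a$ is smooth, and the same applies to $a^{-1}$.
\end{proof}

\begin{prop}\label{prop-smooth}
In part (2) of Example \ref{ex}, let $U\subset F_2$ be a small closed ball. Consider two flag structures close to the standard one for which $\pi_1'=\pi_1$ outside $\pi_2^{-1}(U)$. Then every isomorphism $a$ between them is a diffeomorphism.
\end{prop}

\begin{proof}
The projections to $F_2$ of the fibers of $\pi_1'$ are closed curves which agree with light rays outside $U$. Some of them miss $U$, and none is contained in $U$. Since $a_2$ maps these curves to the corresponding curves of the second structure, the open set $\{p\notin U:a_2(p)\notin U\}$ is not empty. By Lemma \ref{lem-haw}, $a_2$ is a local diffeomorphism on it.

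Next consider the maps $f\mapsto d\pi_i'(V'_j)_f$ from $F$ to the Grassmann bundle of $TF_i$. For the standard structure they are immersions, because the bracket $V_1\times V_2\to E_{\al_1+\al_2}$ is non--zero on each pair of non--zero vectors. So they are immersions for nearby structures. Where $a_i$ is a local diffeomorphism, it maps the projected fibers of $\pi_j'$ to projected fibers, so its differential intertwines these immersions. It follows that $a$ is a local diffeomorphism at $f$ if and only if $a_i$ is one at $\pi_i'(f)$.

The set on which $a$ is a local diffeomorphism is therefore non--empty and saturated for both fibrations. The distribution $V_1'\oplus V_2'$ is bracket generating, so by Chow's theorem any two points of $F$ are joined by a chain of fibers. Hence this set is all of $F$.
\end{proof}

\subsection{Infinite dimensional families}\label{4.2}
With smoothness at hand, we can separate isomorphism classes by counting jets.

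\begin{thm}\label{thm-moduli}
Let $X$ be $SL(3,\R)/SO(3)$, $SL(3,\mathbb C)/SU(3)$, $SL(3,\mathbb H)/Sp(3)$, $E_{6(-26)}/F_4$, or $SO_0(2,n)/SO(2)\times SO(n)$ with $n\geq3$. For every $N$ and every $\epsilon>0$ there is a continuous family, parametrized by the unit ball in $\R^N$, of pairwise non--isometric complete metrics on $X$ with $\Ric=-\frac12g$, whose curvature is everywhere $\epsilon$--close to that of $X$.
\end{thm}

\begin{proof}
Fix $f_0\in F$, and let $p$ denote coordinates on $F_2$ around $\pi_2(f_0)$. For projective planes, choose coordinates $(x,z)$ on $F_1$ in which the submanifolds $\pi_1(\pi_2^{-1}(p))$ are graphs $z=S(x,p)$. For $SO(2,n)$, choose Darboux coordinates $(x,y,z)$ in which they are given by $z=S(x,p)$ and $y=\partial_xS(x,p)$. In both cases $(x,p)$ are coordinates on $F$ around $f_0$.

Fix a cutoff function $\chi$ with small support that equals $1$ near $f_0$. Let $P$ be the space of polynomials in $(x,p)$ of degree at most $k$ with the same target as $S$. For small $q\in P$, replacing $S$ by $S+\chi q$ defines a map $\pi_1'$, and hence a flag structure $\cF_q$ as in Example \ref{ex}. We view $\cF_q$ as a submanifold of $F_1\times F_2$. Its $k$--jet at the point with $(x,p)$--coordinates $f_0$ determines $q$.

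By \cite{BK} and Proposition \ref{prop-smooth}, an isomorphism from $\cF_q$ to $\cF_{q'}$ is given by diffeomorphisms $a_1$ and $a_2$. Let $f$ be the point that is mapped to $f_0$. Then $q'$ is a smooth function of $q$, $f$, and the $k$--jets of $a_1$ and $a_2$ at the projections of $f$. So all pairs $(q,q')$ with $\cF_q\cong\cF_{q'}$ lie in the image of a smooth map $\zeta:Z\to P\times P$, where $Z$ is the manifold of these data.

Put $D=\dim F$. Since $\dim F_i\leq D-1$, we have $\dim Z\leq\dim P+Ck^{D-1}$, whereas $\dim P\geq k^D/D!$. We may thus choose $k$ such that $\dim Z+2N<2\dim P$.

Let $\mathcal A$ be the space of affine maps $\iota:\R^N\to P$. For $s\neq s'$, the linear map $\iota\mapsto(\iota(s),\iota(s'))$ is onto. Hence the set of all $(\iota,s,s',z)$ with $s\neq s'$ and $\zeta(z)=(\iota(s),\iota(s'))$ is a manifold of dimension
\[
\dim\mathcal A+2N+\dim Z-2\dim P<\dim\mathcal A .
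\]
Its projection to $\mathcal A$ has measure zero. For any sufficiently small $\iota$ outside this projection, the structures $\cF_{\iota(s)}$ with $|s|\leq1$ are pairwise non--isomorphic. Now apply Theorems \ref{thm-ex} and \ref{thm-rec}.
\end{proof}

\subsection{Asymptotic symmetry for $SL(3,\R)/SO(3)$}\label{4.3}
So far we have only claimed that the curvature stays close to the symmetric one. For real projective planes it converges to it, as it does for Poincar\'e--Einstein metrics.

In this case $F$ can be identified with the projectivized tangent bundle of $F_i$ via $f\mapsto d\pi_i(V_j)_f$. Under this identification, $V_1\oplus V_2$ is the canonical contact distribution. In the proof of Proposition \ref{prop-fill} we now choose $\ph_i(f)=d\pi_i'(V_j')_f$. This satisfies $\pi_i\circ\ph_i=\pi_i'$, and it maps $V_1'\oplus V_2'$ to $V_1\oplus V_2$. Moreover $TF_i=W_1$, so $\Theta_i=\id$ and $g_i=g_X$.

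\begin{thm}\label{thm-asy}
Let $X=SL(3,\R)/SO(3)$ and let $\delta=\|\cF\|$ be sufficiently small. Then for each $\epsilon>0$ the curvature of $g_\cF$ is $\epsilon$--close to that of $X$ outside a compact set.
\end{thm}

\begin{proof}
Let $x_n$ be a sequence tending to infinity, and let $g$ be the metric from Proposition \ref{prop-fill}. We claim that, for a subsequence, there are local diffeomorphisms $\iota_n$ from an exhausting sequence of balls around $o$ into $X$ with the following properties: $\iota_n(o)=x_n$, the metrics $\iota_n^*g$ agree with $g_X$ up to a factor $1+O(\delta)$, and all their derivatives are locally bounded.

Suppose first that $t_1(x_n)$ is bounded; the case of $t_2$ is the same. Then balls of fixed radius around $x_n$ eventually lie in the region $\{t_1\leq t_2,\ |H|>R\}$. There we consider the diffeomorphism $\Xi:\Phi(\ph_1(f),H)\mapsto\Psi(f,H)$, which is the identity for $t_1\leq2$. On that part the required comparison of $g$ with $g_X=g_1$ was made in the proof of Proposition \ref{prop-fill}. For $t_1\geq2$ we have $g=\Psi_*g_0$, and we repeat the overlap computation with $A=d\ph_1\circ\Theta$. This map preserves $V_1$ and $V_1\oplus V_2$, and $\al_1(H)\leq\al_2(H)\leq(\al_1+\al_2)(H)$ in our region. So all the exponents $(\be_b-\be_a)(H)$ that occur are non--positive. Thus $\Xi^*g$ agrees with $g_X$ up to a factor $1+O(\delta)$ and has bounded derivatives. We obtain $\iota_n$ by composing $\Xi$ with isometries of $g_X$.

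Otherwise we may assume that $t_1(x_n)$ and $t_2(x_n)$ tend to infinity and that $f(x_n)$ converges. On balls of fixed radius around $x_n$, the Gram matrix and the structure functions \eqref{brackets} then converge to constants, with all derivatives. The only bracket of two of the $e_a$ that survives is the one of the two simple roots. Its coefficient differs from the standard value by a factor $1+O(\delta)$. After rescaling the field for $\al_1+\al_2$ by this factor, the limiting constants are those obtained from $g_X$. They are the structure constants of the Iwasawa group $AN\cong X$, whose exponential map is a diffeomorphism.

Let $\iota_n$ be given by the time one flows from $x_n$ of the constant linear combinations of the rescaled frame. Along rays, the pulled back coframe satisfies a linear ordinary differential equation with the structure functions as coefficients. So it converges locally smoothly to the Maurer--Cartan form of $AN$. Hence $\iota_n^*g$ converges to a left invariant metric that agrees with $g_X$ up to a factor $1+O(\delta)$. This proves the claim.

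Since $g_\cF=g+h$ with $\|h\|_{2,1/2}\leq C\delta$ and $N(h)=0$, elliptic regularity shows that the claim also holds for $g_\cF$. A subsequence of the $\iota_n^*g_\cF$ thus converges locally smoothly to an Einstein metric on $X$ that agrees with $g_X$ up to a factor $1+O(\delta)$. By part (2) of Theorem \ref{thm-bam}, this limit is isometric to $g_X$. So along a subsequence the curvature of $g_\cF$ at $x_n$ converges to that of $X$. As the sequence $x_n$ was arbitrary, the theorem follows.
\end{proof}

\begin{remark}\label{rem-end}
(1) We do not claim convergence of the curvature for the other spaces. For quaternionic and octonionic planes, the nilpotent Lie algebra given by the leading terms in \eqref{brackets} may vary along $F$. This is the kind of anisotropy found in rank one in \cite{AB}.

(2) Theorems \ref{thm-ex} and \ref{thm-rec} hold for all irreducible spaces of rank two, but we have constructed non--trivial flag structures only for the spaces in Theorem \ref{thm-moduli}. We also leave open whether isomorphic flag structures always yield isometric metrics, and which boundary structures of lower regularity can be filled in.
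\end{remark}

\end{document}
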